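\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\e}{\mathrm{e}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\diam}{diam}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title{Convex ancient mean curvature flows in hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
To each nonzero nonatomic Radon measure on the ideal boundary of the hyperbolic plane, or on an open arc of it, we associate a convex ancient solution to curve shortening flow whose rescaled enclosed area tends to that measure as $t\to-\infty$. We show that, geodesics aside, there are no other convex ancient solutions, closed or not. We also classify the closed ancient mean curvature flows of nonnegative sectional curvature in $\HH^{n+1}$ for every $n\ge2$. They correspond bijectively to the (possibly singular) conformal metrics of nonnegative sectional curvature and finite volume on the sphere at infinity.
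\end{abstract}

\maketitle

\section{Introduction}

An ancient solution to a parabolic equation is one that has existed for all sufficiently negative times. Diffusion has had infinitely long to act on it, so one may hope to list all examples. For mean curvature flow, the basic problem of this kind is to classify the convex ancient solutions in the three space forms.

In the Euclidean plane, the list consists of the lines, shrinking circles, Angenent ovals and Grim Reapers \cite{DHS,BLT}; see \cite{CSSZ} for the recent extension to flows of finite entropy. In $\R^{n+1}$, a non-flat convex ancient solution sweeps out a slab or all of space \cite{Wang}, a closed uniformly pinched one is a shrinking sphere \cite{HS}, and the noncollapsed ones are now classified \cite{ADS,BaLa,BC}. In the round sphere, only equators and shrinking spheres occur \cite{BrLo,HS}.

Much less is known in hyperbolic space. The solitons in $\HH^2$ have been determined \cite{dST,WX}, and Lei, Xu and Zhao \cite{LXZ} characterized the shrinking spheres by a pointwise pinching condition. To our knowledge, the classification problem has remained open even for closed convex curves.

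Our first theorem solves the problem in $\HH^2$, without assuming compactness or bounded curvature. We write $|\cdot|$ for hyperbolic volume, and $P_I$ for the closed half-plane whose ideal boundary is the compact arc $I\subset\partial_\infty\HH^2$. Our conventions on solutions are given in Section \ref{sec:prelim}.

\begin{thm}\label{thm:curves}
Let $\{\partial K_t\}_{t\in(-\infty,\omega)}$ be a convex ancient curve shortening flow in $\HH^2$ other than a stationary geodesic. The set $U$ of ideal points at which $K_t$ does not accumulate is open, connected and independent of $t$, and it carries a nonzero nonatomic Radon measure $\mu$ such that
\begin{equation}\label{eq:trace}
\e^t\,|K_t\cap P_I|\to\mu(I)\;\;\text{as}\;\;t\to-\infty\;\;\text{for every compact arc}\;\;I\subset U\,.
\end{equation}
The closure of $\bigcup_tK_t$ is the convex hull of $\spt\mu\cup(\partial_\infty\HH^2\setminus U)$.

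Conversely, given a connected open set $U\subset\partial_\infty\HH^2$ and a nonzero nonatomic Radon measure $\mu$ on $U$, there is exactly one maximal convex ancient solution with these data. It is closed if and only if $U=\partial_\infty\HH^2$, and in that case $\omega=\log(\mu(U)/2\pi)$.
\end{thm}

We call $(U,\mu)$ the \emph{trace} of the solution. Shrinking circles correspond to multiples of visual measures. In the upper half-plane model, the horocycles $y=\e^t$ have trace $(\R,dx)$, and the equidistant curves $y=\e^tx$ have trace $((0,\infty),dx/x)$. Every nonempty perfect subset of the circle is the support of a finite nonatomic measure. So a closed convex ancient solution can sweep out a half-plane, or the convex hull of a Cantor set, in contrast with \cite{Wang}.

In higher dimensions we consider closed hypersurfaces of nonnegative sectional curvature. In Euclidean space this condition is equivalent to convexity. In $\HH^{n+1}$ it says that the principal curvatures satisfy $\kappa_i\kappa_j\ge1$ for $i\neq j$, so it lies between convexity and horospherical convexity.

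Each $x\in\HH^{n+1}$ determines a round \emph{visual metric} $g_x$ on $\partial_\infty\HH^{n+1}$, and these metrics are mutually conformal. For a compact set $K$, let $g_K$ be the pointwise maximum of $g_x$ over $x\in K$. Fix a point $o$. We call $g=\e^{2u}g_o$, where $u$ takes values in $(-\infty,\infty]$, \emph{admissible} if it has finite volume and is the pointwise limit of a nondecreasing sequence of smooth conformal metrics of nonnegative sectional curvature.

\begin{thm}\label{thm:hypersurfaces}
Let $n\ge2$, and let $\{\partial K_t\}_{t\in(-\infty,\omega)}$ be a closed convex ancient mean curvature flow in $\HH^{n+1}$ with nonnegative sectional curvature. As $t\to-\infty$, the metrics $\e^{2nt}g_{K_t}$ increase to an admissible metric. Every admissible metric arises from exactly one maximal solution of this kind.

When $n=2$, taking the curvature measure of the limit identifies these solutions, modulo time translation, with the nonnegative measures on $S^2$ of mass $4\pi$ whose atoms all have mass less than $2\pi$.
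\end{thm}

We again call the limit the \emph{trace}. If it is continuous, then all principal curvatures tend to $1$ as $t\to-\infty$ (Proposition \ref{prop:asymptotics}). Since shrinking spheres have round traces, there is an infinite-dimensional family of asymptotically umbilic solutions which are not spheres, in contrast with \cite{HS}. For $n\ge2$ we make no claim about noncompact solutions, or about convex solutions with some negative sectional curvature. Note that the reaction term in \eqref{eq:h} below does not preserve convexity alone.

The strategy comes from the work of Langford, Liu and McNamara \cite{LLM} on the disc, which builds on that of Bourni and Langford \cite{BoLa}. One takes a limit of very old solutions controlled by explicit barriers, extracts from an arbitrary solution a leading coefficient at $t=-\infty$, and shows by comparison that this coefficient determines the solution. Here the ideal boundary plays the part of their unstable critical arc, and their coefficient, a single number, becomes a measure or a metric. As these may be very rough, the avoidance principle must be supplemented by integrated comparison arguments.

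Some other ideas are borrowed. Integrating the equation once to prove uniqueness is a device used by Barles, Biton and Ley \cite{BBL} for Euclidean graphs. The last part of Proposition \ref{prop:caps} is an elementary relative of the delayed regularity of Sobnack and Topping \cite{ST}. Nonatomic measures also appear as initial data for Ricci flow on surfaces in the work of Topping and Yin \cite{TY}.

\section{Preliminaries}\label{sec:prelim}

The ambient curvature is $-1$. A \emph{convex solution} is a family of closed convex sets $K_t\subset\HH^{n+1}$ with nonempty interior, whose boundaries are smooth, nonempty, connected and mutually diffeomorphic, and move with inward normal speed $H=\sum\kappa_i$. We require the spacetime track $\bigcup_tK_t\times\{t\}$ to be relatively closed, with smooth boundary $\bigcup_t\partial K_t\times\{t\}$. The sets $K_t$ then decrease in time, and the avoidance principle applies to any two solutions of which one is closed (that is, compact). A solution is \emph{maximal} if it has no extension to later times.

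Polar coordinates $(r,\theta)$ about a pole $o$ identify $\partial_\infty\HH^{n+1}$ with $S^n$. If $o$ is interior to $K_t$, then $K_t=\{r\le R(\theta,t)\}$. The radial function $R$ is infinite exactly where $K_t$ accumulates. Elsewhere it is smooth and satisfies
\begin{equation}\label{eq:radial}
R_t=-H\sec\beta\,,\qquad|\tan\beta|=\frac{|\nabla R|}{\sinh R}\,,
\end{equation}
where $\beta$ is the angle between $\partial_r$ and the outward unit normal $\nu$.

\begin{lem}\label{lem:regularity}
Let $V\subset S^n$ be open. Suppose that $B_\delta(o)\subset K_t$ for $t\in(t_0,t_1)$ and that $R\le C$ on $V\times(t_0,t_1)$. If $V'\Subset V$ and $\varepsilon>0$, then each derivative of $R$ is bounded on $V'\times[t_0+\varepsilon,t_1)$ in terms of its order, $n$, $\delta$, $C$, $V$, $V'$ and $\varepsilon$.
\end{lem}
\begin{proof}
The distance $d$ from $o$ to a tangent hyperplane is given by $\sinh d=\sinh R\cos\beta$. By convexity $d\ge\delta$, so $|\nabla R|$ is bounded. The quasilinear equation \eqref{eq:radial} is therefore uniformly parabolic, and the interior H\"older gradient and Schauder estimates \cite{Lieberman} apply.
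\end{proof}

In particular, a closed solution which stays convex can be continued until its enclosed volume tends to zero.

Suppose that $n=1$. Convexity of closed curves is preserved, as $\kappa_t=\kappa_{ss}+\kappa^3-\kappa$. Give $\beta\in(-\frac\pi2,\frac\pi2)$ the sign of $R_\theta$. Then
\begin{equation}\label{eq:kappa}
ds=\sinh R\sec\beta\,d\theta\;\;\text{and}\;\;\kappa\,ds=(\cosh R-\beta_\theta)\,d\theta\,,
\end{equation}
so \eqref{eq:radial} reads $(\cosh R)_t=\beta_\theta-\cosh R$. In terms of $\tau:=\e^t$ and $v:=\tau\cosh R$, this is the conservation law
\begin{equation}\label{eq:conservation}
v_\tau=\beta_\theta\,,\qquad\tan\beta=\frac{\tau v_\theta}{v^2-\tau^2}\,.
\end{equation}
The part of $K_t$ in the sector over an arc $I$ has area $\int_I(\cosh R-1)\,d\theta$. This sector differs from $P_I$ by a triangle, whose area is at most $\pi$. Hence
\begin{equation}\label{eq:sector}
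\left|\e^t|K_t\cap P_I|-\int_Iv\,d\theta\right|\le3\pi\e^t
\end{equation}
whenever $R$ is finite on $I$.

\begin{prop}[Area estimates]\label{prop:caps}
Consider a convex solution in $\HH^2$, times $s<t$, and a closed half-plane $P$ for which $K_s\cap P$ is compact. The area $A(t):=|K_t\cap P|$ satisfies
\begin{equation}\label{eq:caps}
\e^sA(s)-2\pi\e^t\le\e^tA(t)\le\e^sA(s)\,.
\end{equation}
If $A(s)<t-s$, then $K_t\cap P$ lies within distance $1$ of $\partial P$.
\end{prop}
\begin{proof}
The function $A$ is locally Lipschitz, and $-A'$ is almost everywhere the total curvature of the part of the curve inside $P$. By the Gauss--Bonnet theorem, $-A'=A+\Theta$, where $\Theta$ is as follows. If $\partial P$ meets the interior of the convex set, then $\Theta$ is the sum of the interior angles of the cap at the two ends of its chord. If the set lies in $P$, then $\Theta=2\pi$. Otherwise $A=\Theta=0$. In each case $0\le\Theta\le2\pi$, which gives \eqref{eq:caps}.

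Suppose that some $z\in K_t\cap P$ has distance at least $1$ from $\partial P$. Then $z$ lies in the cap at every time in $[s,t]$. Whenever there is a chord, the triangle it spans with $z$ has area at most $A$ and base angles of sum at most $\Theta$. Its angle at $z$ is at most the angle subtended by $\partial P$, which is at most $2\arcsin(\sech1)<\frac\pi2$. The area and the three angles add up to $\pi$, so $A+\Theta>1$. The same holds when $\Theta=2\pi$. Integrating gives $A(s)\ge t-s$.
\end{proof}

Now let $n\ge2$. The visual metric of $x=(r,\theta)$ is $g_x=\e^{2b_x}g_o$, where
\[
b_x(\xi):=-\log(\cosh r-\sinh r\;\xi\cdot\theta)\,.
\]
As a function of $x$, $-b_x(\xi)$ is a Busemann function of $\xi$. For $\delta\in(0,\frac\pi2)$ we have
\begin{equation}\label{eq:b}
b_x\le b_x(\theta)=r\,,\;\;\text{and}\;\;b_x(\xi)\le-\log\sin\delta\;\;\text{if}\;\;\xi\cdot\theta\le\cos\delta\,.
\end{equation}
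Thus $g_K=\e^{2u_K}g_o$, where $u_K:=\max_{x\in K}b_x$ is the horospherical support function. The ball of radius $r$ about $x$ has support function $r+b_x$. We use the following standard facts about compact convex bodies with smooth boundary \cite{Epstein,EGM}.
\begin{itemize}
\item[(a)] The map $G:\partial K\to S^n$ which sends a point to the end of its outward normal ray is a diffeomorphism, and the maximum defining $u_K(\xi)$ is attained only at $G^{-1}(\xi)$. Moreover, $K=\{x:b_x\le u_K\}$.
\item[(b)] The curvature operator of $G^*g_K$ is diagonal in a principal frame, with eigenvalues $\frac{\kappa_i\kappa_j-1}{(1+\kappa_i)(1+\kappa_j)}$. So $g_K$ has nonnegative sectional curvature if and only if $\partial K$ does.
\item[(c)] If $u\in C^\infty(S^n)$ and $c$ is a sufficiently large constant, then $u+c=u_K$ for a smooth convex body $K$.
\end{itemize}

The next lemma is a simple case of a phenomenon studied in \cite{AC,ACW}.

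\begin{lem}\label{lem:preserved}
Mean curvature flow preserves the class of closed convex hypersurfaces of $\HH^{n+1}$ with nonnegative sectional curvature.
\end{lem}
\begin{proof}
In an evolving orthonormal frame, the second fundamental form $h$ satisfies
\begin{equation}\label{eq:h}
(\partial_t-\Delta)h=(|h|^2+n)h-2H\,\mathrm{I}\,.
\end{equation}
The conditions $\kappa_i>0$ and $\kappa_i\kappa_j\ge1$, $i\ne j$, define a closed convex symmetric subset of $\R^n$, and hence a closed convex $O(n)$-invariant set of matrices. If $\kappa_i\kappa_j=1$ at a point of this set, then $\kappa_i$ and $\kappa_j$ are the two smallest eigenvalues. The reaction term in \eqref{eq:h} then gives
\[
\frac{d}{dt}(\kappa_i\kappa_j)=2(|h|^2+n)-2H(\kappa_i+\kappa_j)=2\sum_k(\kappa_k-\kappa_i)(\kappa_k-\kappa_j)\ge0\,.
\]
So the set is preserved by the reaction ODE, and therefore by the flow, by Hamilton's maximum principle \cite{Hamilton}.
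\end{proof}

For a solution in this class we write $u^t:=u_{K_t}+nt$, so that $\e^{2nt}g_{K_t}=\e^{2u^t}g_o$.

\begin{prop}[\emph{A priori} estimates]\label{prop:apriori}
On a closed convex solution with nonnegative sectional curvature, the following hold at times $s\le t$.
\begin{itemize}
\item[(i)] $u^t\le u^s$.
\item[(ii)] If $a+b_x\le u^s$ and $\e^{a-nt}>2$, then $K_t\supset B_r(x)$, where $2\cosh r=\e^{a-nt}$.
\item[(iii)] $\e^{n^2t}|K_t|\le\frac1{n2^n}\int_{S^n}\e^{nu^s}$.
\item[(iv)] If $t\ge s+1$, then $\diam K_t\le C(n)|K_{t-1}|$.
\end{itemize}
\end{prop}
\begin{proof}
Since $\kappa_i+\kappa_j\ge2\sqrt{\kappa_i\kappa_j}\ge2$, we have $H\ge n$. By (a), $\partial_tu_{K_t}=-H\circ G^{-1}$. This proves (i).

Under the hypotheses of (ii), $K_s$ contains $B_{a-ns}(x)$, by (a). The radius $\rho$ of a shrinking sphere keeps $\e^{nt}\cosh\rho$ constant, so the claim follows from the avoidance principle.

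By \eqref{eq:b}, $K_t\subset\{r\le u^t(\theta)-nt\}$. Integrating $\sinh^nr\le2^{-n}\e^{nr}$ gives (iii).

Finally, (i) and (a) show that $K_{t-1}$ contains the unit ball about each point of $K_t$. Placing disjoint unit balls along a diameter of $K_t$ gives (iv).
\end{proof}

By (i), an ancient solution in this class has a lower semicontinuous limit $u:=\lim_{t\to-\infty}u^t$. We refer to both $u$ and $\e^{2u}g_o$ as its trace. We will repeatedly use Dini's argument: if continuous functions on $S^n$ increase to a limit which is everywhere greater than a continuous function $\varphi$, then they eventually exceed $\varphi$.

\section{Existence}

We begin with curves. Fix a connected open set $U\subset S^1$ and a nonzero nonatomic Radon measure $\mu$ on $U$, and put $E:=S^1\setminus U$.

\begin{lem}[Very old solutions]\label{lem:old}
There are a time $T$, a disc $B$, times $t_j\to-\infty$ and closed convex solutions $\{\partial K^j_t\}_{t\in[t_j,T]}$ in $\HH^2$ with the following properties.
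\begin{itemize}
\item[(i)] For each $t\le T$ and each compact arc $I\subset U$, as $j\to\infty$,
\[
\mu(I)-2\pi\e^t-o(1)\le\e^t|K_t^j\cap P_I|\le\mu(I)+o(1)\,.
\]
\item[(ii)] For each $t\le T$, each compact set $J\subset U$ has a neighbourhood in $\HH^2\cup S^1$ which $K_t^j$ avoids for all large $j$.
\item[(iii)] $B\subset K^j_T$ for all $j$.
\item[(iv)] Each $\xi\in E$ is a limit of points $z_j\in K^j_T$.
\end{itemize}
\end{lem}
\begin{proof}
Choose smooth positive functions $f_j$ on $S^1$ such that $\int_If_j\to\mu(I)$ for compact arcs $I\subset U$, and $\int_If_j\to\infty$ for arcs $I$ whose interior meets $E$. If $U=S^1$, mollify $\mu$ at scale $1/j$ and add $1/j$. Otherwise, exhaust $U$ by compact arcs $I_j$, and do the same to the sum of $\mu|_{I_j}$ and the uniform measure of mass $j$ on $S^1\setminus I_j$.

By \eqref{eq:kappa} and the formula for $\beta$ in \eqref{eq:conservation}, the set $\{\cosh r\le\e^{-t_j}f_j(\theta)\}$ is convex if $t_j\le-j$ is sufficiently negative. Let $K_t^j$ be its evolution from time $t_j$. For as long as it exists, \eqref{eq:sector} and \eqref{eq:caps} give
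\begin{equation}\label{eq:old}
\int_If_j-3\pi\e^{t_j}-2\pi\e^t\le\e^t|K_t^j\cap P_I|\le\int_If_j+3\pi\e^{t_j}
\end{equation}
for every arc $I$. Choose a compact arc $I_*\subset U$ and a time $T$ with $2\pi\e^T<\mu(I_*)$. For large $j$, the lower bound shows that the solution exists beyond time $T$. Properties (i) and (iv) now follow from \eqref{eq:old}.

As $\mu$ has no atoms, we can cover $J$ by the interiors of finitely many compact arcs $I\subset U$ with $\mu(I)<\e^{t-1}$. For large $j$, each of these has $|K^j_{t-1}\cap P_I|<1$. By Proposition \ref{prop:caps}, $K_t^j$ then contains no point of $P_I$ at distance greater than $1$ from $\partial P_I$. This proves (ii).

In particular, the convex sets $K_T^j\cap P_{I_*}$ lie in a fixed compact set, and their areas have a positive lower bound. After passing to a subsequence, they contain a common disc.
\end{proof}

\begin{thm}\label{thm:existence1}
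There is a convex ancient solution in $\HH^2$ with trace $(U,\mu)$.
\end{thm}
\begin{proof}
Move the pole to the centre of $B$, and let $R_j$ be the radial functions of the solutions in Lemma \ref{lem:old}. By (ii), (iii) and Lemma \ref{lem:regularity}, a subsequence converges locally smoothly on $U\times(-\infty,T)$ to a solution $R$ of \eqref{eq:radial}. Set $R=\infty$ on $E$.

Let $\xi\in E$ and $L>0$. The set $K_T^j$ contains the convex hull of $B$ and $z_j$, where $z_j\to\xi$. So there is a neighbourhood of $\xi$ on which $R_j(\cdot,t)\ge L$ for all $t\le T$ and all large $j$. It follows that $R_j\to R$ pointwise on $S^1$, and that $R\to\infty$ at the ends of $U$, uniformly in $t$. Hence the sets $K_t:=\{r\le R(\theta,t)\}$ form a convex ancient solution, and they accumulate exactly on $E$.

By (ii) and bounded convergence, the areas in (i) converge to $|K_t\cap P_I|$. Letting $t\to-\infty$ gives \eqref{eq:trace}.
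\end{proof}

\begin{thm}\label{thm:existence2}
Let $n\ge2$, let $\e^{2u}g_o$ be admissible, and set $T:=\frac1n(\min u-2)$. There is a closed convex solution in $\HH^{n+1}$, defined for $t\in(-\infty,T)$, with nonnegative sectional curvature and trace $u$.
\end{thm}
\begin{proof}
Let $u_j\nearrow u$ be as in the definition of admissibility. By Dini's argument, we may assume that $u_j\ge\min u-\frac12$. By (b) and (c), there are times $t_j\to-\infty$ and smooth convex bodies with support functions $u_j-nt_j$ whose boundaries have nonnegative sectional curvature. Let $K_t^j$ be their evolutions from time $t_j$.

By Lemma \ref{lem:preserved} and Proposition \ref{prop:apriori}(ii), $K^j_t$ contains $B_1(o)$ for $t\le T$. In particular, it exists up to time $T$. Since $\int\e^{nu_j}\le\int\e^{nu}<\infty$, parts (iii) and (iv) bound $\diam K^j_t$ for each $t$, uniformly for large $j$. By Lemma \ref{lem:regularity}, a subsequence converges smoothly to a closed convex ancient solution with nonnegative sectional curvature. By part (i), this solution has $u^t\le u$.

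For the reverse inequality, fix $\xi\in S^n$ and $c<u(\xi)$. Let $x=(\ell,\xi)$ and $a=c-\ell$. If $\ell$ is large, then $a+b_x<u$ on $S^n$, by \eqref{eq:b} and the lower semicontinuity of $u$. So $a+b_x\le u_j$ for large $j$. By part (ii), when $t$ is very negative the limit contains $B_{r(t)}(x)$, where $2\cosh r(t)=\e^{a-nt}$. Hence
\[
u^t(\xi)\ge r(t)+\ell+nt\to c\;\;\text{as}\;\;t\to-\infty\,.\qedhere
\]
\end{proof}

\subsection{Asymptotics}

Solutions with continuous trace will serve as comparison solutions, so we describe them more closely.

\begin{prop}\label{prop:asymptotics}
Let $n\ge2$. Suppose that a closed convex ancient solution with nonnegative sectional curvature has finite continuous trace $u$. Then, as $t\to-\infty$, we have $R+nt\to u$ and $\kappa_i\to1$ uniformly, and
\begin{equation}\label{eq:volume}
\e^{n^2t}|K_t|\to\frac1{n2^n}\int_{S^n}\e^{nu}\,.
\end{equation}
\end{prop}
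\begin{proof}
By Dini's theorem, $u^t\to u$ uniformly. Given $\varepsilon>0$, choose $\delta$ so that $u$ oscillates by less than $\varepsilon$ on balls of radius $\delta$. If $t$ is sufficiently negative, then \eqref{eq:b} shows that every $x=(r,\theta)$ with $r\le u(\theta)-nt-2\varepsilon$ satisfies $b_x\le u_{K_t}$, and so lies in $K_t$. On the other hand, $R+nt\le u^t\le u$. Thus $R+nt\to u$ uniformly, and \eqref{eq:volume} follows.

Take $t_k\to-\infty$ and $x_k\in\partial K_{t_k}$, and let $r_k$ be the distance from $o$ to $x_k$. A ball of fixed radius about $x_k$ subtends a vanishing angle at $o$. Within such a ball, and for bounded $t$, $\partial K_{t_k+t}$ therefore lies between the spheres about $o$ of radii $r_k-nt\pm o(1)$. After applying isometries, these flows converge locally uniformly to a moving horosphere. The convergence is smooth near $x_k$, by Lemma \ref{lem:regularity} with the pole at unit distance from $x_k$ towards $o$. So $\kappa_i(x_k)\to1$.
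\end{proof}

\section{Uniqueness}

\subsection{Unique asymptotics}

We now show that an arbitrary solution has a trace of the required kind, starting again with curves.

\begin{prop}\label{prop:trace}
Every convex ancient solution in $\HH^2$ other than a stationary geodesic has the properties stated in the first paragraph of Theorem \ref{thm:curves}.
\end{prop}
\begin{proof}
Let $E_t$ be the set of ideal points at which $K_t$ accumulates. Its complement is the radial projection of the connected curve $\partial K_t$. So $E_t$ is empty if the curves are closed, and is otherwise a point or a closed arc. For $s<t$ we have $E_t\subset E_s$, and equality is clear unless $E_s$ is an arc. In that case $K_s$ contains the half-plane $P$ over $E_s$. By comparison with shrinking circles, $K_t$ contains all points of $P$ sufficiently far from $\partial P$. Thus $E_t=E_s$. Call this set $E$, and its complement $U$.

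Take the pole in the interior of some $K_T$, and lift $U$ to $\R$ if $U=S^1$. By \eqref{eq:conservation}, there is a function $F$ on $U\times(0,\e^T]$ with
\begin{equation}\label{eq:potential}
F_\theta=v\;\;\text{and}\;\;F_\tau=\beta\,.
\end{equation}
Since $|\beta|<\frac\pi2$, $F(\cdot,\tau)$ converges uniformly as $\tau\to0$ to a continuous nondecreasing function $F_0$, and
\begin{equation}\label{eq:potential bound}
|F-F_0|\le\tfrac\pi2\tau\,.
\end{equation}
The measure $\mu:=dF_0$ is Radon and nonatomic. It satisfies \eqref{eq:trace}, by \eqref{eq:sector}. In particular, it does not depend on the pole.

Let $\Lambda:=E\cup\spt\mu$, and let $\Omega$ be the closure of $\bigcup_tK_t$. By \eqref{eq:trace}, the convex set $\Omega$ accumulates at every point of $\Lambda$, so it contains the convex hull of $\Lambda$. By \eqref{eq:caps}, $|K_t\cap P_I|\le\e^{-t}\mu(I)$. So $\Omega$ avoids the interior of $P_I$ whenever $I\c\Lambda=\emptyset$, and hence equals the hull. If $\mu=0$, this forces $E$ to be an arc and each $K_t$ to be the half-plane over it, a case we have excluded.
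\end{proof}

The next lemma determines the flux $\beta$ at an end of $U$ near which the mass is finite.

\begin{lem}\label{lem:ends}
Fix $t$, and let $U=(\theta_-,\theta_+)$. If $\cosh R$ is integrable near $\theta_\pm$, then $\beta\to\pm\frac\pi2$ as $\theta\to\theta_\pm$.
\end{lem}
\begin{proof}
By symmetry, it suffices to treat $\theta_+$. Put $\delta:=\theta_+-\theta\in(0,1)$ and $\eta:=\delta\cosh R(\theta)$. In the Klein model, the closure of $K_t$ is a Euclidean convex body with radial function $\tanh R$, and it contains the ideal point $\theta_+$. It therefore contains the isosceles triangle with apex $o$ and legs of length $\tanh R(\theta)$ in the directions $\theta$ and $\theta_+$. So $\tanh R\ge\cos\frac\delta2\tanh R(\theta)$ on $[\theta,\theta_+)$. This gives $\sech^2R\le\frac{\delta^2}4+\frac{\delta^2}{\eta^2}$ there, and hence
\[
\int_\theta^{\theta_+}\cosh R\ge\left(\tfrac14+\eta^{-2}\right)^{-1/2}\,.
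\]
It follows that $\eta\to0$ as $\theta\to\theta_+$.

The function $p:=\coth R$ is the restriction to $S^1$ of the gauge of this body. The gauge is convex, so $1=p(\theta_+)\ge p(\theta)\cos\delta+p_\theta(\theta)\sin\delta$. Thus, at $\theta$,
\[
\tan\beta=-p_\theta\sinh R\ge\frac{\cosh R\cos\delta-\sinh R}{\sin\delta}=\frac{\e^{-R}}{\sin\delta}-\tan\tfrac\delta2\cosh R\ge\frac1{2\eta}-\eta\,,
\]
and the right hand side tends to infinity.
\end{proof}

In higher dimensions, the trace exists by monotonicity. What remains is to bound its volume.

\begin{prop}\label{prop:finite}
Let $n\ge2$. The trace of a closed convex ancient solution with nonnegative sectional curvature is admissible.
\end{prop}
\begin{proof}
Fix $t_0<\omega$ and consider times $t\le t_0$. Then $u^t\ge-C_0$ for some $C_0$. By (b), the metrics $g^t:=\e^{2u^t}g_o$ have nonnegative sectional curvature. We must show that $\int\e^{nu}<\infty$.

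Define $D(x):=\inf_{S^n}(u-b_x)$. If $a<D(x)$, then $a+b_x\le u^s$ for all very negative $s$. By Proposition \ref{prop:apriori}(ii), it follows that $D\le nt+\log2$ outside $K_t$. Each $K_t$ is compact, so $D(x)\to-\infty$ as $x\to\infty$. Choose $\ell\ge1$ such that $D+\log2\le-C_0-1$ on $\partial B_\ell(o)$.

Fix $p\in S^n$, and identify $S^n\setminus\{\pm p\}$ with the cylinder $\R\times S^{n-1}$ by setting $\xi\cdot p=\tanh s$. Then $g^t=\e^{2w}g_{\mathrm{cyl}}$, where $w:=u^t-\log\cosh s$. If $e$ is a unit vector tangent to $S^{n-1}$, then the sectional curvature of $g^t$ on the plane spanned by $\partial_s$ and $e$ is
\[
\e^{-2w}\left(-w_{ss}-\nabla^2w(e,e)+w_s^2+(\nabla_ew)^2-|\nabla w|^2\right)\,.
\]
Hence $w_{ss}+\nabla^2w(e,e)\le0$. It follows that $m(s):=\min w(s,\cdot)$ is concave. Indeed, if not, then $w-cs-\delta s^2$ would have a local minimum for some $c\in\R$ and $\delta>0$, and at that point $w_{ss}+\nabla^2w(e,e)\ge2\delta$. As $m(s)+|s|$ is bounded, the concave function $m$ is $1$-Lipschitz. For $x=(\ell,p)$ we therefore have
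\[
u-b_x\ge u^t-b_x=w+\log\cosh(s-\ell)\ge m(\ell)-\log2\,.
\]
Thus $m(\ell)\le-C_0-1$, whereas $m(0)\ge-C_0$. By concavity, $m(s)\le-C_0-s/\ell$ for $s\ge\ell$. Put $\varepsilon:=1/\ell$, and let $\mathcal B_\rho(p)$ denote a ball for $g_o$. We have shown that
\begin{equation}\label{eq:min}
\min_{\partial\mathcal B_\rho(p)}\e^{u^t}\le C\rho^{\varepsilon-1}\;\;\text{for}\;\;\rho\le\rho_0\,,
\end{equation}
where $C$ and the small constant $\rho_0$ are independent of $p$ and $t$.

Suppose that $n\ge3$. Since $g^t$ has nonnegative scalar curvature, $\phi:=\e^{(n-2)u^t/2}$ satisfies $\Delta\phi\le\frac{n(n-2)}4\phi$ on $(S^n,g_o)$. The weak Harnack inequality \cite[Theorem 8.18]{GT} bounds the $L^q$ mean of $\phi$ on a small ball by a multiple of its infimum there, for each $q<\frac n{n-2}$. Taking $q=\frac2{n-2}$ and using \eqref{eq:min} gives $\int_{\mathcal B_\rho(p)}\e^{u^t}\le C\rho^{n-1+\varepsilon}$. Let $d_t$ and $d_o$ be the distances of $g^t$ and $g_o$. Integrating along the $g_o$-geodesics from $p$, we obtain
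\[
\int_{\mathcal B_{\rho_0}(p)}d_t(p,\cdot)\le C\int_{\mathcal B_{\rho_0}(p)}\e^{u^t}d_o(p,\cdot)^{1-n}\le C\sum_{k\ge0}2^{-k\varepsilon}\,,
\]
with integrals taken with respect to $g_o$. If $d_o(p,p')\le\rho_0$, then averaging the triangle inequality over $\mathcal B_{\rho_0}(p)\cap\mathcal B_{\rho_0}(p')$ gives $d_t(p,p')\le C$. So the diameters of the metrics $g^t$ are bounded. By Bishop's inequality, so are their volumes, and the claim follows by monotone convergence.

Suppose that $n=2$. By Dini's argument, \eqref{eq:min} also holds for $u$. Since $1-\Delta u^t\ge0$, the function $u$ is locally the sum of a smooth function and a superharmonic function, and $\sigma:=1-\Delta u$ is a nonnegative measure. In a small conformal coordinate disc $\mathcal B$ about $p$, the Riesz decomposition gives
\begin{equation}\label{eq:Riesz}
u(z)=-\frac1{2\pi}\int_{\mathcal B}\log|z-z'|\,d\sigma(z')+O(1)\;\;\text{near}\;\;p\,.
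\end{equation}
If $\sigma(\{p\})\ge2\pi$, then $\e^u\ge c/|z-p|$ near $p$, contrary to \eqref{eq:min}. So we may choose $\mathcal B$ with $\sigma(\mathcal B)<2\pi$. As in \cite{BM}, Jensen's inequality now bounds $\e^{2u}$ near $p$ by a multiple of an average of the functions $|z-z'|^{-\sigma(\mathcal B)/\pi}$. So $\e^{2u}$ is integrable near $p$.
\end{proof}

\subsection{Uniqueness}

For curves, we apply the maximum principle to the potentials \eqref{eq:potential}, which converge uniformly however singular $\mu$ may be.

\begin{prop}\label{prop:unique1}
Two convex ancient solutions in $\HH^2$ with the same trace $(U,\mu)$, $\mu\ne0$, agree for as long as both are defined.
\end{prop}
\begin{proof}
We first show that the solutions agree for $t\le T$ whenever $K^1_T$ and $K_T^2$ have a common interior point. Take this point as the pole, and choose potentials $F_1$ and $F_2$ with the same limit $F_0$. There is a constant $c>0$ such that $v_i\ge(1+c)\tau$ on $U\times(0,\e^T]$. Given $\delta>0$ and a small $\varepsilon>0$, consider
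\[
\Phi:=F_1-F_2-\varepsilon\chi(F_2)-\delta\tau\,,
\]
where $\chi(y):=\sqrt{1+y^2}$ if $U\ne S^1$, and $\chi:=0$ if $U=S^1$.

We claim that $\sup\Phi$ is attained if it is positive. By \eqref{eq:potential bound}, $\Phi\le\pi\tau$. If $U=S^1$, then $\int_{S^1}v_i\,d\theta=\mu(S^1)$ by \eqref{eq:conservation}, so $\Phi$ is periodic and the claim follows. Otherwise, consider an end of $U$. If $F_0$ is unbounded there, then $\Phi\to-\infty$ uniformly in $\tau$. If $F_0$ is bounded there, then Lemma \ref{lem:ends} applies to both solutions at each time. By dominated convergence,
\[
\Phi(\theta,\tau)\le\int_0^{\e^T}|\beta_1-\beta_2|(\theta,\tau')\,d\tau'\to0
\]
as $\theta$ tends to that end. This proves the claim.

At a positive maximum, set $\lambda:=1+\varepsilon\chi'(F_2)$. The conditions $\Phi_\theta=0$, $\Phi_{\theta\theta}\le0$ and $\Phi_\tau\ge0$ read
\[
v_1=\lambda v_2\,,\qquad(v_1)_\theta\le\lambda(v_2)_\theta+\varepsilon\chi''(F_2)v_2^2\,,\qquad\beta_1\ge\lambda\beta_2+\delta\,.
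\]
Since $|\chi'|\le1$ and $|\chi''|\le1$, the first two relations and \eqref{eq:conservation} give
\[
\tan\beta_1\le q\tan\beta_2+C\varepsilon\,,\;\;\text{where}\;\;q:=\frac{\lambda(v_2^2-\tau^2)}{\lambda^2v_2^2-\tau^2}\;\;\text{satisfies}\;\;|q-1|\le C\varepsilon\,.
\]
Here $C$ depends only on $c$ and $T$. As $|\arctan(qy)-\arctan y|\le\frac12|\log q|$ for all $y$, we obtain $\beta_1\le\beta_2+C\varepsilon$, with a larger $C$. This contradicts the third relation if $\varepsilon$ is small compared with $\delta$. So $\Phi\le0$. Letting $\varepsilon\to0$ and then $\delta\to0$ gives $F_1\le F_2$. By symmetry $F_1=F_2$, and the solutions agree for $t\le T$.

By Proposition \ref{prop:trace}, the two solutions sweep out the same open convex set. So they have a common interior point at very negative times, and hence agree at such times. If they agree before some time $T$ at which both are defined, then $K_T^1=K_T^2$. An interior point of this set remains interior to both solutions slightly longer, so they agree slightly longer. The proposition follows.
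\end{proof}

In higher dimensions we compare volumes instead. This requires a monotonicity property of $\int_{\partial K}H-n^2|K|$, which for $n=2$ is a multiple of the $W$-volume of Krasnov and Schlenker \cite{KS}. Ghomi and Spruck \cite{GS} have used similar divergence identities to compare nested convex hypersurfaces.

\begin{lem}\label{lem:total}
Let $K$ and $L$ be smooth compact convex bodies in $\HH^{n+1}$, $n\ge2$, with $L$ in the interior of $K$. Suppose that the closure of $\HH^{n+1}\setminus L$ is smoothly foliated by the boundaries of convex bodies containing $L$, that $\partial L$ is a leaf, and that all leaves have nonnegative sectional curvature. Then
\[
\int_{\partial K}H-\int_{\partial L}H\ge n^2|K\setminus L|\,.
\]
\end{lem}
\begin{proof}
Let $N$ be the outward unit normal to the leaves, and put $Y:=(\dv N)N-\nabla_NN$. In terms of the principal curvatures of the leaves,
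\[
\dv Y=(\dv N)^2-\mathrm{tr}\big((\nabla N)^2\big)-\mathrm{Ric}(N,N)=\sum_{i\ne j}\kappa_i\kappa_j+n\ge n^2\,.
\]
On $\partial L$ we have $\langle Y,N\rangle=H$. By the divergence theorem, it suffices to prove that $\int_M\langle Y,\nu\rangle\le\int_MH$, where $M:=\partial K$ and $\nu$, $h$ and $H$ now refer to $M$.

On $M$, write $N=\cos\phi\,\nu+\sin\phi\,e$, with $\phi\in[0,\pi]$ and $e$ a unit tangent vector. Both $N$ and $\nu$ make acute angles with the radial field from an interior point of $L$, so $\phi<\pi$. The tangent field $\phi e=\frac\phi{\sin\phi}N^\top$ is therefore smooth on $M$. Where $\phi>0$,
\begin{align*}
\langle Y,\nu\rangle={}&\cos\phi\,\dv_MN-\sin\phi\,\langle\nabla_eN,\nu\rangle\\
={}&H\cos^2\phi+h(e,e)\sin^2\phi+e(\phi)+\sin\phi\cos\phi\,\dv_Me\,.
\end{align*}
Setting $H':=H-h(e,e)\ge0$, we obtain
\[
\langle Y,\nu\rangle-\dv_M(\phi e)=h(e,e)+H'\cos^2\phi-(\phi-\sin\phi\cos\phi)\dv_Me\,.
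\]
The subspace orthogonal to $e$ and $\nu$ is tangent to a convex leaf, so the trace of $\nabla N$ over it is nonnegative. That is, $H'\cos\phi+\sin\phi\,\dv_Me\ge0$. Hence
\[
\langle Y,\nu\rangle-\dv_M(\phi e)\le h(e,e)+H'\phi\cot\phi\le H\,.
\]
Where $\phi=0$, the left hand side equals $\dv_MN-\dv_MN^\top=H$. Integrating over $M$ completes the proof.
\end{proof}

\begin{prop}\label{prop:unique2}
Let $n\ge2$. Two closed convex ancient solutions with nonnegative sectional curvature and the same trace agree for as long as both are defined.
\end{prop}
\begin{proof}
The common trace $u$ is admissible, by Proposition \ref{prop:finite}. Let $u_j\nearrow u$ be as in the definition. After subtracting $1/j$ from $u_j$, we may assume that $u_j<u$. Theorem \ref{thm:existence2} provides solutions $L^j_t$ with traces $u_j$. All of these, and both given solutions, are defined on a common interval $(-\infty,T)$. Let $K_t$ be either of the given solutions.

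By Dini's argument, $u_{L^j_s}+ns\le u_j<u_{K_s}+ns$ for all very negative $s$. So $L^j_s$ lies in the interior of $K_s$, and this persists for $s<T$ by the avoidance principle. The hypersurfaces $\partial L^j_s$, $s\le t$, move with speed at least $n$, so they foliate the closure of the exterior of $L_t^j$. Lemma \ref{lem:total} gives
\[
\frac d{dt}|K_t\setminus L^j_t|=-\int_{\partial K_t}H+\int_{\partial L^j_t}H\le-n^2|K_t\setminus L^j_t|\,.
\]
Integrate this from time $-\infty$, using Proposition \ref{prop:apriori}(iii) for $K_t$ and \eqref{eq:volume} for $L_t^j$. We obtain
\[
\e^{n^2t}|K_t\setminus L^j_t|\le\frac1{n2^n}\int_{S^n}(\e^{nu}-\e^{nu_j})\,.
\]
The right hand side tends to zero as $j\to\infty$, because $\e^{nu}$ is integrable. So at each time $t<T$ the two convex bodies differ by a null set, and hence coincide. They continue to coincide by uniqueness for the initial value problem.
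\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:curves} and \ref{thm:hypersurfaces}]
Propositions \ref{prop:trace} and \ref{prop:finite} show that every solution has a trace of the stated kind. Theorems \ref{thm:existence1} and \ref{thm:existence2} show that every such trace occurs. By Propositions \ref{prop:unique1} and \ref{prop:unique2}, the solutions with a given trace are all restrictions of one maximal solution.

For closed curves, \eqref{eq:conservation} gives $\e^t(|K_t|+2\pi)=\mu(S^1)$. The solution continues until its area vanishes, so $\omega=\log(\mu(S^1)/2\pi)$.

Finally, let $n=2$. If $u$ is admissible, then $\sigma=1-\Delta u$ is a nonnegative measure of mass $4\pi$. By \eqref{eq:Riesz}, an atom of mass at least $2\pi$ would make the volume infinite. Conversely, let $\sigma$ be a nonnegative measure of mass $4\pi$ with no such atom. It has a potential $u$, unique up to an additive constant, and $\int\e^{2u}<\infty$ by the end of the proof of Proposition \ref{prop:finite}. The smooth functions $u_\varepsilon:=\e^{\varepsilon\Delta}u-\varepsilon$ satisfy $-\partial_\varepsilon u_\varepsilon=1-\Delta u_\varepsilon=\e^{\varepsilon\Delta}\sigma\ge0$. So they define metrics of nonnegative curvature, and they increase to $u$ as $\varepsilon\searrow0$. Thus $u$ is admissible. Adding a constant to $u$ translates the solution in time.
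\end{proof}

\begin{rem}
In Theorem \ref{thm:curves}, isometries act on traces by push-forward, and replacing $K_t$ by $K_{t+s}$ multiplies $\mu$ by $\e^{-s}$. In the upper half-plane model, take $U=\R$ and extend the standard Cantor measure to $[0,\infty)$ by the rule $\mu(3A)=2\mu(A)$. By uniqueness, the corresponding solution is eternal and satisfies $K_{t+\log2}=3K_t$. It is not a soliton, since no nontrivial one-parameter group of isometries preserves the infinite, totally disconnected set $\spt\mu$. So $\HH^2$, unlike the Euclidean plane, admits nontrivial convex breathers.
\end{rem}

\begin{thebibliography}{99}

\bibitem{AC} B. Andrews and X. Chen, \emph{Curvature flow in hyperbolic spaces}, J. Reine Angew. Math. 729 (2017).

\bibitem{ACW} B. Andrews, X. Chen and Y. Wei, \emph{Volume preserving flow and Alexandrov--Fenchel type inequalities in hyperbolic space}, J. Eur. Math. Soc. 23 (2021).

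\bibitem{ADS} S. Angenent, P. Daskalopoulos and N. \v Se\v sum, \emph{Uniqueness of two-convex closed ancient solutions to the mean curvature flow}, Ann. of Math. 192 (2020).

\bibitem{BaLa} R. H. Bamler and Y. Lai, \emph{Classification of ancient cylindrical mean curvature flows and the Mean Convex Neighborhood Conjecture}, arXiv:2512.24524.

\bibitem{BBL} G. Barles, S. Biton and O. Ley, \emph{Uniqueness for parabolic equations without growth condition and applications to the mean curvature flow in $\R^2$}, J. Differential Equations 187 (2003).

\bibitem{BoLa} T. Bourni and M. Langford, \emph{Classification of convex ancient free-boundary curve-shortening flows in the disc}, Anal. PDE 16 (2023).

\bibitem{BLT} T. Bourni, M. Langford and G. Tinaglia, \emph{Convex ancient solutions to curve shortening flow}, Calc. Var. Partial Differential Equations 59 (2020).

\bibitem{BC} S. Brendle and K. Choi, \emph{Uniqueness of convex ancient solutions to mean curvature flow in $\R^3$}, Invent. Math. 217 (2019).

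\bibitem{BM} H. Brezis and F. Merle, \emph{Uniform estimates and blow-up behavior for solutions of $-\Delta u=V(x)e^u$ in two dimensions}, Comm. Partial Differential Equations 16 (1991).

\bibitem{BrLo} P. Bryan and J. Louie, \emph{Classification of convex ancient solutions to curve shortening flow on the sphere}, J. Geom. Anal. 26 (2016).

\bibitem{CSSZ} K. Choi, D.-H. Seo, W.-B. Su and K.-W. Zhao, \emph{Classification of ancient finite-entropy curve shortening flows}, arXiv:2603.09112.

\bibitem{dST} F. N. da Silva and K. Tenenblat, \emph{Soliton solutions to the curve shortening flow on the 2-dimensional hyperbolic space}, Rev. Mat. Iberoam. 38 (2022).

\bibitem{DHS} P. Daskalopoulos, R. Hamilton and N. \v Se\v sum, \emph{Classification of compact ancient solutions to the curve shortening flow}, J. Differential Geom. 84 (2010).

\bibitem{Epstein} C. L. Epstein, \emph{Envelopes of horospheres and Weingarten surfaces in hyperbolic 3-space}, preprint, Princeton University (1984).

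\bibitem{EGM} J. M. Espinar, J. A. G\'alvez and P. Mira, \emph{Hypersurfaces in $\HH^{n+1}$ and conformally invariant equations: the generalized Christoffel and Nirenberg problems}, J. Eur. Math. Soc. 11 (2009).

\bibitem{GS} M. Ghomi and J. Spruck, \emph{Total mean curvatures of Riemannian hypersurfaces}, Adv. Nonlinear Stud. 23 (2023).

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer (2001).

\bibitem{Hamilton} R. S. Hamilton, \emph{Four-manifolds with positive curvature operator}, J. Differential Geom. 24 (1986).

\bibitem{HS} G. Huisken and C. Sinestrari, \emph{Convex ancient solutions of the mean curvature flow}, J. Differential Geom. 101 (2015).

\bibitem{KS} K. Krasnov and J.-M. Schlenker, \emph{On the renormalized volume of hyperbolic 3-manifolds}, Comm. Math. Phys. 279 (2008).

\bibitem{LLM} M. Langford, Y. Liu and G. McNamara, \emph{Ancient curve shortening flow in the disc with mixed boundary condition}, arXiv:2404.01525.

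\bibitem{LXZ} L. Lei, H. Xu and E. Zhao, \emph{Ancient solution of mean curvature flow in space forms}, Trans. Amer. Math. Soc. 374 (2021).

\bibitem{Lieberman} G. M. Lieberman, \emph{Second order parabolic differential equations}, World Scientific (1996).

\bibitem{ST} A. Sobnack and P. M. Topping, \emph{Delayed parabolic regularity for curve shortening flow}, preprint (2024).

\bibitem{TY} P. M. Topping and H. Yin, \emph{Uniqueness of Ricci flows from nonatomic Radon measures on Riemann surfaces}, Proc. Lond. Math. Soc. 128 (2024).

\bibitem{Wang} X.-J. Wang, \emph{Convex solutions to the mean curvature flow}, Ann. of Math. 173 (2011).

\bibitem{WX} E. Woolgar and R. Xie, \emph{Self-similar curve shortening flow in hyperbolic 2-space}, Proc. Amer. Math. Soc. 150 (2022).

\end{thebibliography}

\end{document}
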